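\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\var}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lg}{lg}
\allowdisplaybreaks

\begin{document}

\title[Relaxation limit for two-fluid plasmas]{Relaxation limit and sharp frequency threshold for the two-fluid Navier-Stokes-Maxwell equations with finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-fluid Navier-Stokes-Maxwell system describes two oppositely charged viscous fluids whose relative velocity is relaxed by friction on the time scale $\var^2$. We study the limit $\var\to0$ in $\R^2$ for data of finite energy, without smallness, extra regularity or preparation. At a fixed speed of light, the solutions converge along a subsequence to a global solution of the Navier-Stokes-Maxwell system with solenoidal Ohm's law. If the data converge in $L^2$, the convergence is strong in the energy norm, up to an explicit initial layer. For weak convergence, compactness of the initial electromagnetic field is needed only up to frequencies of order $\var^{-1}$, and this threshold is sharp. When the speed of light also tends to infinity, the solutions converge to magnetohydrodynamics, with no relation between the two parameters. The proofs combine a damped mode for Ohm's law with weighted energy estimates along light rays and a cut-off of small capacity.
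\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the models}
A plasma with two species of equal masses and opposite charges can be modelled by two incompressible fluids, coupled by friction and by the electromagnetic field \cite{GY}. In the scaling of Ars\'enio, Ibrahim and Masmoudi \cite{AIM}, the velocities $u^\pm$ and the fields $E,B$ solve
\begin{equation}\label{2f}
\left\{\begin{aligned}
&\partial_t u^\pm+u^\pm\cdot\nabla u^\pm-\mu\Delta u^\pm+\nabla p^\pm=\pm\frac1\var(cE+u^\pm\times B)\mp\frac{u^+-u^-}{2\sigma\var^2},\\
&\frac1c\partial_tE-\curl B=-\frac{u^+-u^-}{2\var},\qquad \frac1c\partial_tB+\curl E=0,\\
&\dv u^\pm=\dv E=\dv B=0.
\end{aligned}\right.
\end{equation}
Here $\mu>0$ is the viscosity, $\sigma>0$ the conductivity, $c>0$ the speed of light, and $\var\in(0,1]$ the relaxation parameter. We take $x\in\R^2$. All vector fields have values in $\R^3$, and $\nabla=(\partial_1,\partial_2,0)$.

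Set $u=(u^++u^-)/2$, $j=(u^+-u^-)/(2\var)$ and $F=(E,B)$. With the Leray projector $\PP$, the system becomes
\begin{equation}\label{main}
\left\{\begin{aligned}
&\partial_tu-\mu\Delta u+\PP\dv(u\otimes u+\var^2j\otimes j)=\PP(j\times B),\\
&\var^2(\partial_tj-\mu\Delta j)+\sigma^{-1}j+\var^2\PP\dv(u\otimes j+j\otimes u)=cE+\PP(u\times B),\\
&\partial_tE-c\curl B=-cj,\qquad \partial_tB+c\curl E=0,
\end{aligned}\right.
\end{equation}
where $u,j,E,B$ are divergence free. An \emph{energy solution} of \eqref{main} is a distributional solution, weakly continuous in time with values in $L^2$, such that for all $t\ge0$
\begin{equation}\label{en}
\|(u,\var j,F)(t)\|_2^2+2\int_0^t\Big(\mu\|\nabla u\|_2^2+\mu\var^2\|\nabla j\|_2^2+\frac1\sigma\|j\|_2^2\Big)ds\le\|(u_0,\var j_0,F_0)\|_2^2 .
\end{equation}
Such a solution exists for all divergence-free $L^2$ data \cite{GISY}.

Formally, letting $\var\to0$ with $c$ fixed gives the Navier-Stokes-Maxwell system with solenoidal Ohm's law,
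\begin{equation}\label{so}
\left\{\begin{aligned}
&\partial_tu^*-\mu\Delta u^*+\PP\dv(u^*\otimes u^*)=\PP(j^*\times B^*),\qquad j^*=\sigma\big(cE^*+\PP(u^*\times B^*)\big),\\
&\partial_tE^*-c\curl B^*=-cj^*,\qquad \partial_tB^*+c\curl E^*=0 .
\end{aligned}\right.
\end{equation}
An \emph{energy solution} of \eqref{so} is a divergence-free distributional solution such that $(u^*,F^*)$ is weakly continuous in $L^2$ and $\nabla u^*,j^*\in L^2_{\rm loc}([0,\infty);L^2)$. If $c\to\infty$ as well, one expects $j^*=\curl B^*$ and the magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_tu^*-\mu\Delta u^*+\PP\dv(u^*\otimes u^*)=\PP(\curl B^*\times B^*),\\
&\partial_tB^*-\sigma^{-1}\Delta B^*=\curl(u^*\times B^*).
\end{aligned}\right.
\end{equation}
For divergence-free $L^2$ data, \eqref{mhd} has a unique solution in $L^\infty L^2\cap L^2\dot H^1$. It is continuous in $L^2$ and satisfies the energy equality. This is classical \cite{ST}, and the third components do not affect the proof.

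\subsection{State of the art}
Three lines of work are relevant here.

\smallskip\noindent\textbf{One-fluid Navier-Stokes-Maxwell equations.}
Most results concern the Ohm law without the projector $\PP$. Masmoudi \cite{Mas} proved global well-posedness in the plane for $u_0\in L^2$ and $F_0\in H^s$ with $s>0$. Small data with a logarithmic gain over $L^2$ were treated in \cite{IK,GIM}. Ars\'enio and Gallagher \cite{AG} obtained bounds uniform in $c$ for $H^s$ fields and deduced the MHD limit. Kang, Lee and Nguyen \cite{KLN} extended the range of regularities and noted that their results carry over to \eqref{so}. The case $s=0$ is described as a central open problem in \cite{HIS}. Yu \cite{Yu1} recently constructed finite-energy solutions of a one-dimensional compressible model; see also \cite{Yu2} for Maxwell-Ohm evolution with a prescribed velocity.

\smallskip\noindent\textbf{Limits of the two-fluid system.}
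For energy solutions, the MHD limit was proved in \cite{AIM} when $c\to\infty$ first and then $\var\to0$. The joint limit was obtained there under an additional condition linking $\var$ to $c$. Guo and Zhang \cite{GZ} justified the limit from \eqref{main} to \eqref{so} for data with additional Sobolev regularity. As pointed out in \cite[Section 1.1]{KLN}, that limit was not known for $L^2$ data, nor was the MHD limit taken in the opposite order.

\smallskip\noindent\textbf{Relaxation of a relative velocity.}
Fei, Shou and Tang \cite{FST} studied the Euler-Navier-Stokes system, where friction also acts only on the difference of two velocities. Building on \cite{CD}, they subtract the limiting constitutive law to form damped modes, split frequencies at $\var^{-1}$, and compare the solution with that of the limit system. Their analysis concerns small data in critical Besov spaces.

\smallskip
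We address the following question: \emph{do the limits from \eqref{main} to \eqref{so} and to \eqref{mhd} hold for all data of finite energy, whatever the relative size of $\var$ and $c$?}

\subsection{Contributions, difficulties and main ideas}
We answer this question positively in the plane. We also determine the frequencies at which oscillations of the initial field can destroy the limit \eqref{so}.

The first difficulty is that \eqref{en} gives no spatial compactness for either factor of the Lorentz force $j\times B$. Since $u$ is not known to lie in $L^1_tL^\infty_x$, Gr\"onwall's lemma does not propagate compactness of the initial field. The second difficulty is that Ohm's law in \eqref{main} is a singularly perturbed, nonlocal evolution equation. The bound on $j$ therefore gives no bound on $u\times B$ in $L^2$.

From \cite{FST} we take the use of a damped mode together with the threshold $\var^{-1}$. Above the threshold, viscosity suppresses the current. Below it, the damped mode reduces the field equations to transport along light rays, with amplification by the flow. The limit solution is too rough for the direct error estimates of \cite{FST}. Instead, we show that amplification is controlled outside a moving set of small capacity, and that a viscous fluid feels almost no force from such a set.

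\subsection{Main results}
We begin with a property of the limit system, proved in Appendix \ref{app}.

\begin{prop}\label{P1}
Every energy solution of \eqref{so} satisfies $(u^*,F^*)\in C([0,\infty);L^2)$ and
\begin{equation}\label{ee}
\|(u^*,F^*)(t)\|_2^2+2\int_0^t\Big(\mu\|\nabla u^*\|_2^2+\frac1\sigma\|j^*\|_2^2\Big)ds=\|(u_0^*,F_0^*)\|_2^2,\qquad t\ge0 .
\end{equation}
\end{prop}

Let $(u^\var,j^\var,F^\var)$ be energy solutions of \eqref{main} whose data satisfy
\begin{equation}\label{data}
\sup_\var\|(u_0^\var,\var j_0^\var,F_0^\var)\|_2<\infty,\qquad (u_0^\var,F_0^\var)\rightharpoonup(u_0^*,F_0^*)\ \text{ in }L^2 .
\end{equation}
We say that they \emph{converge weakly} if, for every $T>0$,
\[
(u^\var,B^\var)\to(u^*,B^*)\ \text{ in }C([0,T];L^2_{\rm weak}),\qquad
(\nabla u^\var,j^\var)\rightharpoonup(\nabla u^*,j^*)\ \text{ in }L^2(0,T;L^2).
\]
When $c$ is fixed, we also require $E^\var\to E^*$ in $C([0,T];L^2_{\rm weak})$.

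\begin{theorem}\label{T1}
Fix $c>0$ and assume \eqref{data}.

\noindent{\rm(i)} Suppose that
\begin{equation}\label{H}
\lim_{N\to\infty}\limsup_{\var\to0}\int_{|\xi|\ge N}\frac{|\widehat{F_0^\var}(\xi)|^2}{1+\var^2|\xi|^2}\,d\xi=0 .
\end{equation}
Then every sequence $\var\to0$ has a subsequence along which the solutions converge weakly to a global energy solution of \eqref{so} with data $(u_0^*,F_0^*)$.

\noindent{\rm(ii)} Suppose that $(u_0^\var,\var j_0^\var,F_0^\var)\to(u_0^*,v_0,F_0^*)$ strongly in $L^2$, so that \eqref{H} holds. Put $j_L^\var=\var^{-1}e^{-t/(\sigma\var^2)}v_0$. Then, along the same subsequence and for every $T>0$,
\begin{align*}
&\big\|\big(u^\var-u^*,\,F^\var-F^*,\,\var(j^\var-j_L^\var)\big)\big\|_{L^\infty(0,T;L^2)}\\
&\qquad+\big\|\big(\nabla(u^\var-u^*),\,j^\var-j_L^\var-j^*,\,\var\nabla j^\var\big)\big\|_{L^2(0,T;L^2)}\longrightarrow0 .
\end{align*}
\end{theorem}

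\begin{remark}
Part (ii) applies to every fixed datum $(u_0^+,u_0^-,E_0,B_0)\in L^2$ of \eqref{2f}. Such data are ill-prepared: the initial current has size $\var^{-1}$. As a by-product, \eqref{so} has a global energy solution for all divergence-free $L^2$ data.
\end{remark}

Condition \eqref{H} allows arbitrary energy at frequencies $|\xi|\gg\var^{-1}$. The next result shows that no scale in the range $1\ll|\xi|\lesssim\var^{-1}$ can be exempted.

\begin{theorem}\label{T2}
Fix $c>0$ and a real $a\in C_c^\infty(\R^2)$, $a\ne0$. Let $\lambda_\var\to\infty$ with $\var\lambda_\var$ bounded, and set
\[
\alpha^\var(t,x)=\lambda_\var^{-1}a(x-cte_1)\sin\big(\lambda_\var(x_1-ct)\big).
\]
The data $u_0^\var=j_0^\var=0$, $E_0^\var=\partial_1\alpha^\var(0)e_3$, $B_0^\var=\curl(\alpha^\var(0)e_3)$ satisfy \eqref{data} with $(u_0^*,F_0^*)=0$. However, no weak limit of the corresponding solutions is an energy solution of \eqref{so} with zero data.
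\end{theorem}

In the MHD regime no compactness assumption is needed.

\begin{theorem}\label{T3}
Let $\var\to0$ and $c=c_\var\to\infty$ in an arbitrary way, and assume \eqref{data}. Then the solutions converge weakly to the solution of \eqref{mhd} with data $(u_0^*,B_0^*)$, and $j^*=\curl B^*$. If moreover $(u_0^\var,B_0^\var,E_0^\var,\var j_0^\var)\to(u_0^*,B_0^*,0,0)$ strongly in $L^2$, then
\[
\|(u^\var-u^*,B^\var-B^*,E^\var,\var j^\var)\|_{L^\infty(\R_+;L^2)}+\|(\nabla(u^\var-u^*),j^\var-j^*,\var\nabla j^\var)\|_{L^2(\R_+;L^2)}\to0 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{T3} removes the condition of \cite{AIM} on $(\var,c)$ in the plane. By a diagonal argument it also gives, for fixed data, the iterated limit in which $\var\to0$ is taken first.
\end{remark}

\begin{remark}
We do not prove uniqueness of energy solutions of \eqref{so}, which is why Theorem \ref{T1} involves a subsequence. We give no rate of convergence, and we make no claim in three dimensions.
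\end{remark}

\subsection{Strategies}
\subsubsection{Reformulation}
Define the effective conductivity and the damped mode by
\begin{equation}\label{Z}
m_\var(\xi)=\frac{1}{\sigma^{-1}+\mu\var^2|\xi|^2},\qquad Z=j-m_\var(D)\PP(cE+u\times B).
\end{equation}
The second equation of \eqref{main} then reads
\begin{equation}\label{Z2}
Z=Z_1+Z_2,\qquad Z_1=-\var^2m_\var(D)\partial_tj,\qquad Z_2=-\var^2m_\var(D)\PP\dv(u\otimes j+j\otimes u).
\end{equation}
Viscosity is kept inside the constitutive law because it is not negligible at frequency $\var^{-1}$. We shall use that, uniformly in $\var$,
\begin{equation}\label{m}
0<m_\var\le\sigma,\qquad |\xi||\nabla m_\var|\lesssim1,\qquad \var^2|\xi|\,m_\var\lesssim\var .
\end{equation}

\subsubsection{Spectral behavior and frequency threshold}
This paragraph is motivation only. The eigenvalues $z$ of the linearized equations for $(j,F)$ solve
\[
(z^2+c^2|\xi|^2)\big(\var^2z+m_\var(\xi)^{-1}\big)+c^2z=0 .
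\]
For fixed $c$, small $\var$ and large $|\xi|$, two roots are close to $\pm ic|\xi|-c^2m_\var(\xi)/2$. Thus the plasma absorbs light when $|\xi|\lesssim\var^{-1}$ and is transparent when $|\xi|\gg\var^{-1}$. In a moving fluid, the energy of a wave with direction $\omega$ grows at the rate $c\,m_\var(u\cdot\omega-c)$. What matters is therefore the integral of $|u|$ along light rays.

\subsubsection{Key ingredients}
Let $\Phi$ be the Bessel potential of an electromagnetic energy density. Where $\Phi$ is large, we test the fluid equation with a cut-off of $\Phi$. The pressure is handled by the bounded kernel behind Maz'ya's proof \cite{Maz} of the planar Bourgain-Brezis inequality \cite{BB}.

Where $\Phi$ is bounded, the energy has finite logarithmic self-interaction. This property survives free transport on average in time, so most of that energy has met only a bounded amplification. We make this precise with a weight in the spirit of Alinhac's ghost weight \cite{Al}. The weight is built from a maximal function of $u$ over polynomially large neighborhoods, an idea familiar from tangential boundary limits in Dirichlet-type spaces \cite{NRS}.

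When $c\to\infty$, rays are not needed. Ohm's law makes $E$ small where $\Phi\le c$, and a localized equipartition of energy transfers this smallness to the high frequencies of $B$.

\subsection{Outline of the paper}
Section \ref{S2} contains the cut-off estimates and a criterion for convergence of the Lorentz force. Sections \ref{S3}, \ref{S4} and \ref{S5} prove Theorems \ref{T1}, \ref{T2} and \ref{T3}. Appendix \ref{app} proves Proposition \ref{P1}.

We fix $T>0$ and usually omit the superscript $\var$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $L^p_TX$ for $L^p(0,T;X)$, and $\langle\cdot,\cdot\rangle$ for the Hermitian $L^2$ product. The symbol $\iint$ without further indication means integration over $(0,T)\times\R^2$. Implicit constants may depend on $T,\mu,\sigma$, the bound in \eqref{data} and a fixed test function, but never on $\var$. In Sections \ref{S2} and \ref{S5} they are also independent of $c$.

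\section{Preliminaries}\label{S2}

\subsection{Uniform bounds and weak limits}
Put $f=j\times B$. By \eqref{en} and Ladyzhenskaya's inequality,
\begin{equation}\label{ub}
\|(u,\var j,F)\|_{L^\infty_TL^2}+\|(u,\var j)\|_{L^2_TH^1\cap L^4_TL^4}+\|j\|_{L^2_TL^2}+\var^{1/2}\|j\|_{L^2_TL^4}+\|f\|_{L^2_TL^1}\lesssim1 .
\end{equation}
The equations show that $\partial_tu$ and $\partial_t(B+\var^2\curl j)$ are bounded in $L^2_TH^{-3}$. For fixed $c$, so is $\partial_tE$. Also $\var^2j\to0$ in $L^\infty_TL^2$. By the Arzel\`a-Ascoli and Aubin-Lions theorems, a subsequence converges weakly in the sense defined above, and $u\to u^*$ in $L^2_TL^2_{\rm loc}$.

This suffices to pass to the limit in the initial data and in every term of \eqref{main} except $f$. When $c\to\infty$, we eliminate $cE$ between Ohm's and Faraday's laws, and Amp\`ere's law gives $j^*=\curl B^*$. So the weak convergence statements in Theorems \ref{T1} and \ref{T3} reduce to
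\begin{equation}\label{goal}
\iint\varphi\cdot f\longrightarrow\iint\varphi\cdot(j^*\times B^*)\qquad\text{for all }\varphi\in C_c^\infty((0,T)\times\R^2;\R^3).
\end{equation}

Fix a smooth radial real function $\phi$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_{k\in\mathbb Z}\phi(2^{-k}\xi)^2=1$ for $\xi\ne0$. Let $S_N=\sum_{k<N}\phi(2^{-k}D)^2$. For fixed $N$, the functions $S_NB$ are uniformly bounded and converge pointwise to $S_NB^*$, hence in $L^2_TL^2_{\rm loc}$.

\begin{lemma}\label{com}
Let $\fm(D)$ be a Fourier multiplier.

\noindent{\rm(a)} If $|\fm|+|\xi||\nabla\fm|\lesssim1$, then $\|[\fm(D),a]b\|_2\lesssim\|\nabla a\|_2\|b\|_2$ for $a\in H^1$, $b\in L^2$.

\noindent{\rm(b)} If its kernel $\mathcal K$ satisfies $\int|y||\mathcal K(y)|\,dy\lesssim\ell^{-1}$, then
\[
\|[\fm(D),a]b\|_1\lesssim\ell^{-1}\|\nabla a\|_2\|b\|_2,\qquad \|[\fm(D),a]b\|_2\lesssim\ell^{-1}\|\nabla a\|_\infty\|b\|_2 .
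\]
\end{lemma}
\begin{proof}
Part (a) is an elementary relative of the commutator theorem of \cite{CRW}. Since $|\fm(\xi)-\fm(\eta)|\lesssim|\xi-\eta|/(|\xi|+|\eta|)$, it suffices to bound
\[
\int_{\R^4}\frac{|\widehat{\nabla a}(\xi-\eta)|\,|\hat b(\eta)|\,|\hat g(\xi)|}{|\xi|+|\eta|}\,d\xi\,d\eta
\]
by $C\|\nabla a\|_2\|b\|_2\|g\|_2$. On $\{|\eta|\le|\xi|\}$ this follows from the Cauchy-Schwarz inequality and $\int_{|\eta|\le|\xi|}|\xi|^{-2}d\eta=\pi$. The other region is symmetric. For (b), write the commutator as $\int\mathcal K(y)(a(x-y)-a(x))b(x-y)\,dy$.
\end{proof}

\subsection{Energy densities and cut-offs}
Write Maxwell's equations as
\[
\partial_tF+c\sum_{l=1}^2A_l\partial_lF=-c(j,0),\qquad A(\xi)(E,B)=\sum_l\xi_lA_l(E,B)=(-\xi\times B,\ \xi\times E).
\]
The matrix $A(\xi)$ is real symmetric, with eigenvalues $0$ and $\pm|\xi|$. We call $\rho\in C([0,T];L^1)$ \emph{admissible} if $\rho\ge0$ and
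\begin{equation}\label{adm}
\partial_t\rho+c\dv\mathcal S=c\,h,\qquad|\mathcal S|\le\rho,\qquad\|\rho\|_{L^\infty_TL^1}+\|h\|_{L^2_TL^1}\lesssim1 .
\end{equation}
Let $(\fm_n)$ be symbols commuting with $A(\xi)$ such that $\sum_n|\fm_n|^2\lesssim1$. Then $\rho=\sum_n|\fm_n(D)F|^2$ is admissible. Indeed, each $G=\fm_n(D)F$ belongs to $C([0,T];L^2)$, and mollification gives
\begin{equation}\label{poy}
\partial_t|G|^2+c\sum_l\partial_l(A_lG\cdot\overline G)=-2c\operatorname{Re}\big(\fm_n(D)(j,0)\cdot\overline G\big).
\end{equation}

Let $\Gamma>0$ be the kernel of $(1-\Delta)^{-1}$, and put $\Lg r=1+\log_+(1/r)$. Recall that $\Gamma\in L^p$ for $1\le p<\infty$, that $\nabla\Gamma\in L^{3/2}$, and that $\Gamma(x)\lesssim\Lg|x|\lesssim1+\Gamma(x)$. Fix a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. For admissible $\rho$ and $K\ge e$, define
\begin{equation}\label{chi}
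\Phi=1+\Gamma*\rho,\qquad\chi=\theta\Big(\frac{\log\Phi}{\log K}\Big),\qquad\zeta=1-\chi .
\end{equation}
Thus $\chi=0$ where $\Phi\le K$, and $\zeta=0$ where $\Phi\ge K^2$.

\begin{lemma}\label{cut}
We have $|\{\Phi(t)>K\}|\lesssim_pK^{-p}$ for all $1\le p<\infty$, and
\begin{equation}\label{c1}
\|\chi\|_{L^\infty_TH^1}^2+\|\Delta\chi\|_{L^\infty_TL^1}\lesssim K^{-1},\qquad\|\partial_t\chi\|_{L^2_TL^{4/3}}\lesssim cK^{-3},
\end{equation}
where $\Delta\chi$ is measured in total variation. For almost every $t$ and all $a\in H^1$,
\begin{equation}\label{c2}
\|\zeta\sqrt\rho\,a\|_2\lesssim K\|a\|_{H^1},\qquad\|a\nabla\chi\|_2\lesssim\frac{\|a\|_{H^1}}{\log K},\qquad\|a\,\partial_t\chi\|_2\lesssim\frac{c(1+\|h\|_1)}{\log K}\|a\|_{H^1}.
\end{equation}
\end{lemma}
\begin{proof}
By mollification in $x$ we may assume that $\rho$ is smooth in $x$. The first claim follows from $\|\Gamma*\rho\|_p\lesssim_p1$.

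We have $-\Delta\Phi=\rho+1-\Phi\le\rho$ and $\|\Delta\Phi\|_1\le2\|\rho\|_1$. Testing with $(K^{-1}-\Phi^{-1})_+$ gives
\[
\int_{\{\Phi>K\}}\frac{|\nabla\Phi|^2}{\Phi^2}\,dx\le\frac{\|\rho\|_1}{K}.
\]
The chain rule now yields the first bound in \eqref{c1}. With $\Psi=\Gamma*\mathcal S$, we have
\[
\partial_t\Phi=-c\dv\Psi+c\,\Gamma*h,\qquad\|\partial_t\Phi\|_{3/2}\lesssim c(1+\|h\|_1).
\]
H\"older's inequality on $\{\Phi>K\}$ gives the second bound in \eqref{c1}.

Next, multiply the identity $-\Delta\log\Phi=(\rho+1-\Phi)/\Phi+|\nabla\Phi|^2/\Phi^2$ by $a^2$ and integrate by parts. This gives the classical Hardy inequality for a positive supersolution,
\begin{equation}\label{hardy}
\int a^2\Big(\frac\rho\Phi+\frac{|\nabla\Phi|^2}{\Phi^2}\Big)dx\le4\|a\|_{H^1}^2 ,
\end{equation}
and hence the first two bounds in \eqref{c2}. The density $\rho+\mathcal S_l$ is nonnegative, and $\Phi+\Psi_l\le2\Phi$. Applying \eqref{hardy} to this density shows that $\|a\nabla\Psi/\Phi\|_2\lesssim\|a\|_{H^1}$. Finally, $\|a\,\Gamma*h\|_2\lesssim\|a\|_4\|h\|_1$. This proves the last bound.
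\end{proof}

\subsection{The Lorentz force on sets of small capacity}
Let $R$ act as $2\nabla^2\Delta^{-1}-I$ on the first two components and as $0$ on the third. With $\Theta=\operatorname{diag}(\frac12,\frac12,1)$, we have
\begin{equation}\label{PR}
\PP=\Theta-\tfrac12R,\qquad I=\Theta^{-1}\PP+R .
\end{equation}
The fundamental solution $\mathcal B=(8\pi)^{-1}|x|^2\log|x|$ of $\Delta^2$ satisfies
\[
(2\nabla^2-I\Delta)\mathcal B=\frac1{4\pi}\Big(2\frac{x\otimes x}{|x|^2}-I\Big).
\]
This kernel is bounded, so $\|R\psi\|_\infty\lesssim\|\Delta\psi\|_1$ for $\psi\in C_c^\infty$.

\begin{lemma}\label{red}
Let $\varphi$ be as in \eqref{goal}, let $\rho$ be admissible, and let $B=B^{\rm lo}+B^{\rm mid}+B^{\rm hi}$ in $L^\infty_TL^2$. Along a weakly convergent subsequence,
\begin{align*}
\Big|\iint\varphi\cdot(f-j^*\times B^*)\Big|\lesssim{}&\Big|\iint\zeta\varphi\cdot(j\times B^{\rm mid})\Big|+\|B^{\rm lo}-B^*\|_{L^2(\supp\varphi)}\\
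&+\var^{-1}\|B^{\rm hi}\|_{L^2_TH^{-1}}+cK^{-3}+\varpi(K)+o(1).
\end{align*}
Here $\varpi$ is independent of $\var$ and $\varpi(K)\to0$ as $K\to\infty$. The term $o(1)$ does not depend on $K$, on $\rho$ or on the decomposition.
\end{lemma}
\begin{proof}
For $\psi\in C_c^\infty((0,T)\times\R^2)$, test the first equation of \eqref{main} with the divergence-free field $\Theta^{-1}\PP\psi$. By \eqref{PR} and \eqref{ub},
\[
\Big|\iint f\cdot\psi\Big|\lesssim\|\partial_t\psi\|_{L^2_TL^{4/3}}+\|\nabla\psi\|_{L^2_TL^2}+\|\Delta\psi\|_{L^2_TL^1}.
\]
Apply this to mollifications of $\chi\varphi$ and use dominated convergence. By \eqref{c1},
\[
\Big|\iint\chi\varphi\cdot f\Big|\lesssim K^{-1/2}+cK^{-3}.
\]
Now write
\[
f=\chi f+\zeta j\times B^{\rm mid}+\zeta j\times B^{\rm hi}+\zeta j\times(B^{\rm lo}-B^*)-\chi j\times B^*+j\times B^* .
\]
By \eqref{c2}, $\|\zeta\varphi\times j\|_{L^2_TH^1}\lesssim\|j\|_{L^2_TH^1}\lesssim\var^{-1}$, which handles the third term. The fourth is bounded by the Cauchy-Schwarz inequality. The fifth contributes at most $C\|\chi B^*\|_{L^2_TL^2}$. This tends to zero uniformly as $K\to\infty$, because $B^*$ is fixed and $|\{\chi\ne0\}|\lesssim K^{-1}$. The last term converges weakly to $j^*\times B^*$.
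\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}
In this section $c$ is fixed, and constants may depend on it.

\subsection{Step 1: Frequency localization}
For $k\ge k_0$ put $\lambda=2^k$ and $\ell=\lambda^{9/10}$, where $k_0$ is so large that $\ell\le\lambda/100$. Multiply $\phi(\xi/\lambda)$ by a smooth quadratic partition of unity at scale $\ell$. This gives a family $(p_Q)_{Q\in\mathcal Q_k}$ of $O(\lambda^{1/5})$ real symbols with
\[
\sum_{Q\in\mathcal Q_k}p_Q^2=\phi(\xi/\lambda)^2,\qquad\supp p_Q\subset\{|\xi-\xi_Q|\le\ell\},\qquad|\nabla^np_Q|\lesssim_n\ell^{-n},
\]
where $\lambda/2\le|\xi_Q|\le2\lambda$. Write $P_Q=p_Q(D)$.

For $\kappa=\pm$, let $\Pi^\kappa(\xi)$ be the orthogonal eigenprojector of $A(\xi)$ for the eigenvalue $\kappa|\xi|$. Then $\Pi^++\Pi^-=\operatorname{diag}(\PP,\PP)$. Define $G_Q^\kappa=\Pi^\kappa(D)P_QF$, so that $P_QF=G_Q^++G_Q^-$ and
\begin{equation}\label{hw}
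\partial_tG_Q^\kappa+i\kappa c|D|G_Q^\kappa=-c\,\Pi^\kappa(D)P_Q(j,0).
\end{equation}
Put $n_Q=\|P_QF_0\|_2+\|P_Qj\|_{L^2_TL^2}$. Then
\begin{equation}\label{nQ}
\sum_{k\ge k_0}\sum_{Q\in\mathcal Q_k}n_Q^2\lesssim1,\qquad\sum_{Q\in\mathcal Q_k}n_Q\lesssim\lambda^{1/10}.
\end{equation}

\begin{lemma}\label{str}
For $Q\in\mathcal Q_k$,
\[
\|G_Q^\kappa\|_{L^\infty_TL^2}\lesssim n_Q,\qquad\|G_Q^\kappa\|_{L^2_TL^\infty}\lesssim\lambda^{3/4}n_Q,\qquad\big\||G_Q^+||G_Q^-|\big\|_{L^2_TL^2}\lesssim\ell^{1/2}n_Q^2 .
\]
\end{lemma}
\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to treat scalar free waves $g^\pm=e^{\mp ict|D|}g_0^\pm$ with spectrum in $\{|\xi-\xi_Q|\le\ell\}$. The first bound is clear. At frequency $\lambda$, the propagator maps $L^1$ to $L^\infty$ with norm $O(\lambda^{3/2}|t|^{-1/2})$. Since $|t|^{-1/2}$ is locally integrable, the $TT^*$ argument gives the second bound.

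The space-time Fourier transform of $g^+g^-$ is a constant multiple of
\[
\int\delta\big(\tau+c|\eta|-c|\xi-\eta|\big)\,\hat g_0^+(\eta)\,\hat g_0^-(\xi-\eta)\,d\eta .
\]
When $\eta$ and $\xi-\eta$ both lie in the above ball, the derivative of $\eta\mapsto|\eta|-|\xi-\eta|$ in the direction $\xi_Q/|\xi_Q|$ is at least $1$. Hence the delta measure has mass $O(\ell)$ there. The Cauchy-Schwarz inequality and Plancherel's theorem give the third bound.
\end{proof}

\subsection{Step 2: Weighted estimate along light rays}
Let $\varrho\ge0$ be an even mollifier supported in the unit ball, and let $\varrho_\lambda=\lambda^2\varrho(\lambda\,\cdot)$. Set
\[
u_k=\varrho_\lambda*u,\qquad U_k(t,x)=\sup_y\big(1-\lambda^{1/20}|x-y|\big)_+|u_k(t,y)| .
\]
Then $|u_k|\le U_k$. Since $\|\varrho_\lambda\|_{H^{-1}}\lesssim\sqrt k$,
\begin{equation}\label{uk}
\|u-u_k\|_2\lesssim\lambda^{-1}\|\nabla u\|_2,\qquad\|U_k\|_\infty+\lambda^{-1/20}\|\nabla U_k\|_\infty\lesssim\sqrt k\,\|u\|_{H^1}.
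\end{equation}
For $Q\in\mathcal Q_k$ and $\omega=\kappa\xi_Q/|\xi_Q|$, define
\[
X_Q^\kappa(t,x)=c\sigma\int_0^tU_k\big(s,x-c(t-s)\omega\big)\,ds,\qquad W_Q^\kappa=e^{-X_Q^\kappa}.
\]
The weight $W=W_Q^\kappa$ satisfies $0<W\le1$, $W(0)=1$, and
\begin{equation}\label{W}
(\partial_t+c\,\omega\cdot\nabla)W=-c\sigma U_kW,\qquad\|\nabla W\|_{L^\infty_TL^\infty}+\|\partial_tW\|_{L^2_TL^\infty}\lesssim\sqrt k\,\lambda^{1/20}.
\end{equation}
Given $k_0\le N\le N'$, let $\sum'$ denote the sum over $N\le k\le N'$, $Q\in\mathcal Q_k$ and $\kappa=\pm$.

\begin{prop}\label{P32}
For $0\le t\le T$, uniformly in $N$ and $N'$,
\[
\sum\nolimits'\int W_Q^\kappa|G_Q^\kappa|^2(t)\,dx\ \lesssim\ \tau_{N,N'}:=\sum_{k=N}^{N'}\|\phi(2^{-k}D)F_0\|_2^2+2^{-N/40}+\var^{1/2}.
\]
\end{prop}
\begin{proof}
Write $G=G_Q^\kappa$ and $G'=G_Q^{-\kappa}$. By \eqref{poy} and \eqref{W},
\begin{equation}\label{id}
\begin{aligned}
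&\int W|G|^2(t)\,dx-\|G(0)\|_2^2+c\sigma\int_0^t\!\!\int U_kW|G|^2\\
&\qquad=c\sum_l\int_0^t\!\!\int\partial_lW\,(A_l-\omega_l)G\cdot\overline G-2c\operatorname{Re}\int_0^t\big\langle\Pi^\kappa(D)P_Q(j,0),WG\big\rangle .
\end{aligned}
\end{equation}
We estimate the right-hand side in four parts.

\smallskip\noindent\textbf{Part I. The flux.}
Let $\Pi_0=\Pi^\kappa(\xi_Q)$. Differentiating $A(\xi)\Pi^\kappa(\xi)=\kappa|\xi|\Pi^\kappa(\xi)$ and multiplying by $\Pi^\kappa$ gives $\Pi_0(A_l-\omega_l)\Pi_0=0$. Moreover, $\|G-\Pi_0G\|_2\lesssim\lambda^{-1/10}\|G\|_2$. Hence the first term on the right of \eqref{id} is $O(\sqrt k\,\lambda^{-1/20}n_Q^2)$.

\smallskip\noindent\textbf{Part II. The damped mode.}
In the last term of \eqref{id}, insert $j=m_\var(D)\PP H+Z_1+Z_2$ with $H=cE+u\times B$. By \eqref{m} and \eqref{ub},
\[
\|Z_2\|_{L^1_TL^2}\lesssim\var\|u\|_{L^2_TL^4}\|j\|_{L^2_TL^4}\lesssim\var^{1/2}.
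\]
By the Cauchy-Schwarz inequality in $Q$, the total contribution of $Z_2$ to $\sum'$ is $O(\var^{1/2})$.

For $Z_1$ we integrate by parts in time. By \eqref{hw} and \eqref{W}, $\|\partial_t(WG)\|_{L^2_TL^2}\lesssim\lambda n_Q$. Also $\var^2\lambda m_\var\lesssim\var$ on $\supp p_Q$. The total contribution of $Z_1$ is therefore at most a constant times
\[
\sum\nolimits'\Big(\var^2\|P_Qj(0)\|_2+\var^2\|P_Qj(t)\|_2+\var\|P_Qj\|_{L^2_TL^2}\Big)n_Q\lesssim\var .
\]

\smallskip\noindent\textbf{Part III. Freezing the coefficients.}
Let $\tilde p_Q$ be a bump function at scale $\ell$, equal to $1$ on $\{|\xi-\xi_Q|\le\ell\}$ and supported in the doubled ball. Put $\fm=m_\var\Pi^\kappa\tilde p_Q$ and $m_Q=m_\var(\xi_Q)$. Since $\Pi^\kappa(\PP H,0)=\Pi^\kappa(H,0)$, the remaining integral is
\[
\int_0^t\big\langle(P_QH,0),\fm(D)(WG)\big\rangle .
\]
We have $\fm(D)G=m_\var(D)G$. Lemma \ref{com}(b), \eqref{m} and \eqref{W} give
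\[
\|\fm(D)(WG)-m_QWG\|_2\lesssim\lambda^{-1/10}n_Q .
\]
By Bernstein's inequality and \eqref{uk},
\[
\|\phi(D/\lambda)(u\times B)\|_2\lesssim\big(\|u_k\|_\infty+\lambda\|u-u_k\|_2\big)\|B\|_2\lesssim\sqrt k\,\|u\|_{H^1}.
\]
Thus $\sum_{Q\in\mathcal Q_k}\|P_QH\|_{L^2_TL^2}^2\lesssim k$. Replacing $\fm(D)(WG)$ by $m_QWG$ costs $O(\sqrt k\,\lambda^{-1/10})$ after summation over $\mathcal Q_k$.

Next, Lemma \ref{com}(b) and \eqref{uk} give
\[
\|P_Q(u\times B)-u_k\times P_QB\|_{L^2_TL^1}\lesssim\ell^{-1}.
\]
We pair this difference with $WG\in L^2_TL^\infty$. By Lemma \ref{str} and \eqref{nQ}, the error summed over $\mathcal Q_k$ is $O(\ell^{-1}\lambda^{3/4}\lambda^{1/10})=O(\lambda^{-1/20})$.

Define the matrix $\mathcal L_v$ by $\mathcal L_v(E,B)=(cE+v\times B,0)$. Up to the errors above, the last term of \eqref{id} equals
\[
-2c\,m_Q\operatorname{Re}\int_0^t\!\!\int W\,\mathcal L_{u_k}(G+G')\cdot\overline G .
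\]
Pointwise, $-2\operatorname{Re}(\mathcal L_{u_k}G\cdot\overline G)\le|u_k||G|^2$. Since $m_Q\le\sigma$, the part containing $G$ twice is absorbed by the left-hand side of \eqref{id}.

\smallskip\noindent\textbf{Part IV. The counter-propagating wave.}
It remains to bound $\int_0^t\!\int W\mathcal L_{u_k}G'\cdot\overline G$. Let $\nu=\lambda^{19/40}$ and $v=\varrho_\nu*u$. By Lemma \ref{str}, replacing $u_k$ by $v$ costs at most
\[
\|u_k-v\|_{L^2_TL^2}\,\big\||G||G'|\big\|_{L^2_TL^2}\lesssim\nu^{-1}\ell^{1/2}n_Q^2=\lambda^{-1/40}n_Q^2 .
\]
By \eqref{main} and \eqref{ub}, $\partial_tu$ is bounded in $L^2_T(\dot H^{-1}+\PP L^1)$. Hence $\|\partial_tv\|_{L^2_TL^\infty}\lesssim\nu^2$. The matrix $\mathsf a=W\mathcal L_v$ therefore satisfies
\[
\|\mathsf a\|_{L^\infty_TL^\infty}\lesssim\nu,\qquad\|\mathsf a\|_{L^2_TL^\infty}\lesssim\sqrt k,\qquad\|\partial_t\mathsf a\|_{L^1_TL^\infty}\lesssim k\lambda^{1/20}+\nu^2 .
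\]
By \eqref{hw}, the tensor $\mathsf p=\overline G\otimes G'$ solves
\[
\partial_t\mathsf p=2i\kappa c|\xi_Q|\,\mathsf p+\mathsf q,\qquad\|\mathsf p\|_{L^\infty_TL^1}\lesssim n_Q^2,\qquad\|\mathsf q\|_{L^2_TL^1}\lesssim\ell\,n_Q^2 .
\]
Solving this relation for $\mathsf p$ and integrating by parts in time, we get
\[
\Big|\int_0^t\!\!\int\mathsf a:\mathsf p\,\Big|\lesssim\lambda^{-1}\big(\nu+k\lambda^{1/20}+\nu^2+\sqrt k\,\ell\big)n_Q^2\lesssim\lambda^{-1/20}n_Q^2 .
\]

Altogether, the errors in Parts I, III and IV are $O(2^{-k/40})$ at level $k$. Summing over $k\ge N$ and adding Part II proves the proposition.
\end{proof}

\subsection{Step 3: Removal of the weight}
Define $\Phi,\chi,\zeta$ by \eqref{chi}, using the admissible density
\[
\rho=\sum_{k\ge k_0}\sum_{Q\in\mathcal Q_k}\sum_{\kappa=\pm}|G_Q^\kappa|^2 .
\]

\begin{prop}\label{P33}
For $0\le t\le T$ and $L\ge1$,
\[
\sum\nolimits'\int\zeta^2|G_Q^\kappa|^2(t)\,dx\lesssim e^L\tau_{N,N'}+\frac KL .
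\]
\end{prop}
\begin{proof}
Fix $t$. On the set of triples $(Q,\kappa,x)$ occurring in $\sum'$, consider the measure
\[
d\pi=\mathbf 1_{\{\Phi(t,x)\le K^2\}}|G_Q^\kappa(t,x)|^2\,dx .
\]
Its $x$-marginal is bounded by $\rho(t)\,dx$ and is carried by $\{\Phi(t)\le K^2\}$. Using primes for a second copy of the variables, and $\Lg|x|\lesssim1+\Gamma(x)$, we obtain
\begin{equation}\label{I}
\int\Lg|x-x'|\,d\pi\,d\pi'\lesssim K^2 .
\end{equation}

For $0\le s\le t$, put $x_s=x-c(t-s)\omega$. We claim that, for almost every $s$,
\begin{equation}\label{max}
\int U_k(s,x_s)\,d\pi\lesssim\|u(s)\|_{H^1}\Big(\int\Lg|x_s-x_s'|\,d\pi\,d\pi'\Big)^{1/2}.
\end{equation}
Choose $y=y(Q,\kappa,x)$ measurably, from a countable dense set, so that
\[
|y-x_s|\le\lambda^{-1/20},\qquad U_k(s,x_s)\le2(\varrho_\lambda*|u(s)|)(y).
\]
By duality between $H^1$ and $H^{-1}$, the left side of \eqref{max} is at most
\[
C\|u(s)\|_{H^1}\Big(\int(\Gamma*\varrho_\lambda*\varrho_{\lambda'})(y-y')\,d\pi\,d\pi'\Big)^{1/2}.
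\]
The integrand is $O(\Lg d)$, where $d=|y-y'|+\lambda^{-1}+\lambda'^{-1}$. If $d\le1$, then $|x_s-x_s'|\le3d^{1/20}$. If $d>1$, then $\Lg d=1$. In both cases $\Lg d\lesssim\Lg|x_s-x_s'|$, which proves \eqref{max}.

Next, for all $a,b\in\R^2$,
\begin{equation}\label{line}
\int_0^T\Lg|a+sb|\,ds\lesssim\Lg|a| .
\end{equation}
This is clear if $T|b|\le|a|/2$. Otherwise, let $s_0\in\R$ minimize $|a+sb|$. Then $|a+sb|\ge|b||s-s_0|\ge|a||s-s_0|/(2T)$, and we use $\Lg(rr')\le\Lg r+\Lg r'$.

Integrate \eqref{max} in $s$, and apply the Cauchy-Schwarz inequality, \eqref{line} and \eqref{I}. This gives $\int X_Q^\kappa(t,x)\,d\pi\lesssim K$. Therefore $\pi\{X>L\}\lesssim K/L$. On the other hand, Proposition \ref{P32} gives
\[
\pi\{X\le L\}\le e^L\int W\,d\pi\lesssim e^L\tau_{N,N'} .
\]
Since $\zeta^2\le\mathbf 1_{\{\Phi\le K^2\}}$, the result follows.
\end{proof}

\subsection{Step 4: Passage to the limit}
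\begin{proof}[Proof of Theorem \ref{T1}{\rm(i)}]
Fix $M\ge1$ and $N\ge k_0$. Let $N'$ be the largest integer with $2^{N'}\le M/\var$. For small $\var$, apply Lemma \ref{red} with
\[
B^{\rm lo}=S_NB,\qquad B^{\rm mid}=\sum_{k=N}^{N'}\sum_{Q\in\mathcal Q_k}P_Q^2B,\qquad B^{\rm hi}=(1-S_{N'+1})B .
\]
Then $\var^{-1}\|B^{\rm hi}\|_{L^2_TH^{-1}}\lesssim M^{-1}$. For the middle part,
\[
\iint\zeta\varphi\cdot(j\times B^{\rm mid})=\sum_{k=N}^{N'}\sum_{Q\in\mathcal Q_k}\int_0^T\big\langle\zeta\varphi\times P_Qj+[P_Q,\zeta\varphi]\times j,\ P_QB\big\rangle\,dt .
\]
The first terms sum to $O\big((e^L\tau_{N,N'}+K/L)^{1/2}\big)$, by the Cauchy-Schwarz inequality and Proposition \ref{P33}. For the commutators we use $\|\nabla(\zeta\varphi)\|_{L^\infty_TL^2}\lesssim1$, Lemmas \ref{com}(b) and \ref{str}, and \eqref{nQ}. They sum to $O\big(\sum_{k\ge N}2^{-k/20}\big)$. Hence
\begin{align*}
\limsup_{\var\to0}\Big|\iint\varphi\cdot(f-j^*\times B^*)\Big|\lesssim{}&\Big(e^L\limsup_{\var\to0}\tau_{N,N'}+\frac KL\Big)^{1/2}+2^{-N/20}\\
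&+\|(1-S_N)B^*\|_{L^2_TL^2}+\frac1M+K^{-3}+\varpi(K).
\end{align*}
The frequencies in $\tau_{N,N'}$ satisfy $2^{N-1}\le|\xi|\le2M/\var$. So \eqref{H} implies that $\limsup_{\var\to0}\tau_{N,N'}\to0$ as $N\to\infty$, for each fixed $M$. Let $N\to\infty$, then $L\to\infty$, and finally $K,M\to\infty$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}{\rm(ii)}]
Put $j'=j-j_L$. For divergence-free $\psi\in C_c^\infty$, the second equation of \eqref{main} gives
\[
\var^2\partial_t\langle j,\psi\rangle+\sigma^{-1}\langle j,\psi\rangle=O(1)
\]
uniformly in time. Integrating, we find $\sup_t|\langle\var j'(t),\psi\rangle|\to0$. Since $\var j'$ is bounded in $L^\infty_TL^2$, the same holds with $\psi=v_0$. Consequently, $\langle\var j_L(t),\var j'(t)\rangle$ and $\int_0^t\langle j_L,j'\rangle\,ds$ tend to zero uniformly in $t$.

We also have $\|\var j_L(t)\|_2^2+2\sigma^{-1}\int_0^t\|j_L\|_2^2\,ds=\|v_0\|_2^2$. Thus \eqref{en} yields, uniformly on $[0,T]$,
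\begin{equation}\label{en2}
\|(u,F,\var j')(t)\|_2^2+2\int_0^t\Big(\mu\|\nabla u\|_2^2+\mu\var^2\|\nabla j\|_2^2+\frac1\sigma\|j'\|_2^2\Big)ds\le\|(u_0^*,F_0^*)\|_2^2+o(1).
\end{equation}
Note that $j'\rightharpoonup j^*$ in $L^2_TL^2$. By Proposition \ref{P1}, the set $\{(u^*,F^*)(t):t\le T\}$ is compact in $L^2$. Weak convergence and \eqref{ee} therefore give, uniformly on $[0,T]$,
\[
\langle(u,F),(u^*,F^*)\rangle(t)+2\int_0^t\Big(\mu\langle\nabla u,\nabla u^*\rangle+\frac1\sigma\langle j',j^*\rangle\Big)ds=\|(u_0^*,F_0^*)\|_2^2+o(1).
\]
Add \eqref{en2} and \eqref{ee}, and subtract twice this identity. The left-hand side is the squared error in the statement, and the right-hand side is $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}
The data are divergence free, bounded in $L^2$, and tend weakly to zero. By Proposition \ref{P1}, the only energy solution of \eqref{so} with zero data is zero. So suppose, for a contradiction, that $u^*=0$ on $[0,T]$ along some weakly convergent subsequence.

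\subsection{Step 1: No energy is dissipated}
Since $\dv E=\dv B=0$, mollifying Maxwell's equations gives the momentum balance
\[
f=\dv\mathbb T-c^{-1}\partial_t(E\times B),\qquad\mathbb T=E\otimes E+B\otimes B-\tfrac12|F|^2I .
\]
Given $\eta>0$, take $\psi=\curl\big(x_2(1-\theta(\log|x|/\log r))e_3\big)$ with $r$ large. Then $\psi\in C_c^\infty$ is divergence free, $\psi=e_1$ on $\supp a$, $|\psi|\le1+\eta$ and $|\nabla\psi|\le\eta$.

Because $u^*=0$, the first equation of \eqref{main} implies $\iint\psi\cdot f\to0$. The choice of data gives $\int e_1\cdot(E_0\times B_0)\,dx=\frac12\|F_0\|_2^2+o(1)$. Hence
\[
\frac{1+\eta}2\|F(T)\|_2^2\ge\int\psi\cdot(E\times B)(T)\,dx\ge\frac12\|F_0\|_2^2-C\eta-o(1).
\]
As $\eta$ is arbitrary and $u_0=j_0=0$, the energy inequality \eqref{en} forces
\begin{equation}\label{nod}
\|(j,\var\nabla j)\|_{L^2_TL^2}\to0 .
\end{equation}

\subsection{Step 2: Contradiction with Ohm's law}
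Let $F^a=(E^a,B^a)=(\partial_1\alpha\,e_3,\ \curl(\alpha e_3))$. It satisfies Faraday's law exactly, and
\[
\partial_tE^a-c\curl B^a=c\,\partial_2^2\alpha\,e_3=O(\lambda_\var^{-1})\quad\text{in }L^\infty_TL^2 .
\]
Since $F^a(0)=F_0$, \eqref{nod} shows that $F-F^a\to0$ in $L^\infty_TL^2$.

Test the second equation of \eqref{main} on $[0,T]$ with $E^a$. This field is divergence free and bounded, its support lies in a fixed compact set, and its first derivatives are $O(\lambda_\var)=O(\var^{-1})$. After integration by parts, the terms $\var^2\partial_tj$ and $\var^2\dv(u\otimes j+j\otimes u)$ contribute $O(\var)$. The terms $\sigma^{-1}j$ and $\mu\var^2\Delta j$ contribute $o(1)$, by \eqref{nod}. The term $u\times B$ contributes $o(1)$, because $u\to0$ in $L^2_TL^2_{\rm loc}$. But
\[
c\iint E\cdot E^a\longrightarrow\frac{cT}2\|a\|_2^2>0 .
\]
This contradiction proves the theorem.\qed

\section{Proof of Theorem \ref{T3}}\label{S5}
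Fix $M,N\ge1$ and put
\[
\Lambda=(1-M^{-2}\var^2\Delta)^{-1},\qquad\fm(D)=(1-S_N)\Lambda,\qquad(\tilde E,\tilde B,\tilde j)=\fm(D)(E,B,j).
\]
The symbol $\fm\PP$ satisfies the hypothesis of Lemma \ref{com}(a) uniformly, and $\|\tilde F\|_{L^\infty_TH^1}\lesssim M/\var$. Define $\zeta$ by \eqref{chi}, with
\[
K=\sqrt c,\qquad\rho=|\tilde F|^2+\sum_{l,l'=1}^2|\partial_l\partial_{l'}\Delta^{-1}\tilde F|^2 .
\]
This density is admissible uniformly in all parameters. The fields $b_i=\PP(e_i\times\tilde B)$, $i=1,2,3$, satisfy $|b_i|^2\lesssim\rho$.

\subsection{Step 1: The electric field}
Applying $\fm(D)$ to the second equation of \eqref{main} gives
\[
c\tilde E=\var^2\partial_t\tilde j-\sum_iu_ib_i+g,
\]
where
\[
g=\fm(D)\big(\sigma^{-1}j-\mu\var^2\Delta j+\var^2\PP\dv(u\otimes j+j\otimes u)\big)-\sum_i[\fm(D)\PP,u_i](e_i\times B).
\]
By \eqref{ub} and Lemma \ref{com}(a), $\|g\|_{L^1_TL^2}\lesssim_M1$. By \eqref{c2}, $\|\zeta u_ib_i\|_{L^2_TL^2}\lesssim\sqrt c$. Amp\`ere's law and \eqref{c2} also give
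\[
\|\partial_t(\zeta^2\tilde E)\|_{L^2_TL^2}\lesssim_Mc/\var .
\]
Multiply the equation by $\zeta^2\tilde E/c$, and integrate the term $\partial_t\tilde j$ by parts in time. The boundary terms are $O(\var/c)$, and we obtain
\begin{equation}\label{E}
\|\zeta\tilde E\|_{L^2_TL^2}^2\lesssim_Mc^{-1/2}+\frac\var c+\frac{\var^2}c\cdot\frac c\var\longrightarrow0 .
\end{equation}
No relation between $\var$ and $c$ has been used.

\subsection{Step 2: The magnetic field}
Let $\mathcal A=(-\Delta)^{-1}\curl\tilde B$. Then
\[
\curl\mathcal A=\tilde B,\qquad\partial_t\mathcal A=-c\tilde E,\qquad\|\mathcal A\|_2\lesssim2^{-N},\qquad\|\mathcal A\|_{H^1}\lesssim1 .
\]
Test the equation $\curl\tilde B=\tilde j+c^{-1}\partial_t\tilde E$ with $\zeta^2\mathcal A$. This gives
\begin{align*}
\iint\zeta^2|\tilde B|^2={}&\iint\zeta^2|\tilde E|^2+\iint\zeta^2\tilde j\cdot\mathcal A+\frac1c\Big[\int\zeta^2\tilde E\cdot\mathcal A\,dx\Big]_0^T\\
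&+\iint(\nabla\zeta^2\times\tilde B)\cdot\mathcal A-\frac1c\iint\partial_t(\zeta^2)\,\tilde E\cdot\mathcal A .
\end{align*}
By \eqref{c2}, the last two terms are $O(1/\log c)$. Together with \eqref{E}, this yields
\begin{equation}\label{B}
\limsup_{\var\to0}\|\zeta\tilde B\|_{L^2_TL^2}^2\lesssim2^{-N}.
\end{equation}

\subsection{Step 3: Conclusion}
Apply Lemma \ref{red} with $B^{\rm lo}=S_N\Lambda B$, $B^{\rm mid}=\tilde B$ and $B^{\rm hi}=(1-\Lambda)B$. Here $cK^{-3}+\varpi(K)\to0$ and $\var^{-1}\|B^{\rm hi}\|_{L^2_TH^{-1}}\lesssim M^{-1}$. By \eqref{B},
\[
\limsup_{\var\to0}\Big|\iint\varphi\cdot(f-j^*\times B^*)\Big|\lesssim2^{-N/2}+\|(1-S_N)B^*\|_{L^2_TL^2}+M^{-1}.
\]
Letting $N,M\to\infty$ proves \eqref{goal}. The limit solves \eqref{mhd} and lies in $L^\infty L^2\cap L^2\dot H^1$. By uniqueness, the whole family converges.

Now assume that the data converge strongly. Repeat the last argument of Section \ref{S3} with $j_L=0$, $F^*=(0,B^*)$ and the energy equality of \eqref{mhd}. This gives the stated convergence on every interval $[0,T]$.

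To reach $T=\infty$, we recall why $Y=(u^*,B^*)$ tends to zero in $L^2$. The nonlinear terms of \eqref{mhd} are derivatives of quadratic terms, and $\|Y\|_{8/3}^2\lesssim\|Y\|_2^{3/2}\|\nabla Y\|_2^{1/2}$. Duhamel's formula thus gives
\[
\|Y(t)\|_2\le o_{t\to\infty}(1)+C\int_0^t(t-s)^{-3/4}\|\nabla Y(s)\|_2^{1/2}\,ds .
\]
Since $\|\nabla Y\|_2^{1/2}\in L^4(\R_+)$, the average of the right-hand side over $[0,T]$ tends to zero as $T\to\infty$. As $\|Y(t)\|_2$ is nonincreasing, it tends to zero.

Finally, the dissipation on $[0,T]$ converges to $\|Y(0)\|_2^2-\|Y(T)\|_2^2$. By \eqref{en}, the energy at any time $t\ge T$, plus the dissipation on $[T,t]$, is at most $\|Y(T)\|_2^2+o(1)$ as $\var\to0$. The same bound holds for the limit solution. Taking $T$ large completes the proof.\qed

\appendix
\section{Proof of Proposition \ref{P1}}\label{app}
We drop the stars, and constants may now depend on the solution. Put
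\[
f=j\times B,\qquad\rho=|F|^2+\sum_{l,l'}|\partial_l\partial_{l'}\Delta^{-1}F|^2,\qquad b_i=\PP(e_i\times B).
\]
Then $\rho$ is admissible and $|b_i|^2\lesssim\rho$. By Lemma \ref{com}(a),
\begin{equation}\label{crw}
\Big\|\PP(v\times B)-\sum_iv_ib_i\Big\|_{L^2_TL^2}\lesssim\|v\|_{L^2_TH^1}.
\end{equation}
Let $\mathcal V$ be the space of $v\in L^2_TH^1$ with $\PP(v\times B)\in L^2_TL^2$. For $v\in\mathcal V$ define
\[
\mathcal T_t(v)=-\int_0^t\langle j,\PP(v\times B)\rangle\,ds .
\]
Ohm's law shows that $u\in\mathcal V$. If $v\in L^2_TH^1$ and $\iint|v|^2\rho<\infty$, then $v\in\mathcal V$ and $\mathcal T_t(v)=\int_0^t\!\int f\cdot v$.

Let $J_\delta=e^{\delta\Delta}$. Test the fluid equation with $J_\delta^2u$ and let $\delta\to0$. Since $u\in L^4_TL^4$, the convection term disappears, and
\begin{equation}\label{A1}
\frac12\|u(t)\|_2^2-\frac12\|u_0\|_2^2+\mu\int_0^t\|\nabla u\|_2^2\,ds=\lim_{\delta\to0}\int_0^t\!\!\int f\cdot J_\delta^2u .
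\end{equation}
The integrals on the right are bounded uniformly in $t$ and $\delta$. We shall show that their limit is
\[
\mathcal T_t(u)=\int_0^t\big(c\langle j,E\rangle-\sigma^{-1}\|j\|_2^2\big)\,ds .
\]
Adding the identity $\frac12\|F(t)\|_2^2-\frac12\|F_0\|_2^2=-c\int_0^t\langle j,E\rangle\,ds$ then gives \eqref{ee}. Strong continuity follows from \eqref{ee} and weak continuity.

\medskip\noindent\textbf{Step 1: Decomposition of the velocity.}
As in \cite{AG}, we separate the part of $u$ driven by the force:
\[
u=V+\PP z,\qquad z(t)=\int_0^te^{\mu(t-s)\Delta}f\,ds,\qquad V(t)=e^{\mu t\Delta}u_0-\int_0^te^{\mu(t-s)\Delta}\PP(u\cdot\nabla u)\,ds .
\]
We have $V\in L^2_TL^\infty$. For the first term of $V$, this follows from $L^2\subset\dot B^{-1}_{\infty,2}$ and the heat characterization of Besov norms \cite[Theorem 2.34]{BCD}. For the second, use $u\cdot\nabla u\in L^{4/3}_TL^{4/3}$, the bound $\|e^{t\Delta}\|_{L^{4/3}\to L^\infty}\lesssim t^{-3/4}$, and the Hardy-Littlewood-Sobolev inequality in time. By \eqref{PR},
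\[
u=w+\Theta z,\qquad w=V-\tfrac12Rz .
\]

\medskip\noindent\textbf{Step 2: The nonlocal part.}
Let $h_\tau$ be the heat kernel, and let $\bar h_\tau(x)$ be its average over the disc of radius $|x|$ centered at the origin. Solving the radial Poisson equation shows that the kernel of $Re^{\tau\Delta}$ is $(h_\tau-\bar h_\tau)(2x\otimes x/|x|^2-I)$. Its size is at most a constant times
\[
\mathsf k(\tau,x)=\frac{|x|^2}{\tau^2+|x|^4}=-\partial_\tau\arctan\frac{|x|^2}\tau .
\]
The function $\arctan(|x|^2/\tau)$ is bounded, and its spatial gradient is $O(\tau^{-1/2})$. Test \eqref{adm} with $\arctan(|x-y|^2/|t-s|)$, separately on $s<t$ and $s>t$. This gives
\begin{equation}\label{A2}
\sup_{t,x}\,(\mathsf k\star\rho)(t,x)\lesssim1,\qquad\text{where }(\mathsf k\star g)(t,x)=\iint\mathsf k(t-s,x-y)g(s,y)\,dy\,ds .
\end{equation}
By the Cauchy-Schwarz inequality,
\[
(\mathsf k\star|f|)^2\le(\mathsf k\star|j|^2)(\mathsf k\star|B|^2)\lesssim\mathsf k\star|j|^2 .
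\]
Fubini's theorem and \eqref{A2} then show that $\bar w=\|V(t)\|_\infty+\mathsf k\star|f|$ satisfies $\iint\bar w^2\rho<\infty$. In particular, $|f|\bar w$ is integrable.

Since $\mathsf k$ decreases in $\tau>0$, we have $|J_\delta^2w|\lesssim\bar w$ uniformly in $\delta$. Also $J_\delta^2w\to w$ almost everywhere, because $w(t)\in L^1+L^2$. Hence $|w|\lesssim\bar w$, and dominated convergence gives
\begin{equation}\label{A3}
\int_0^t\!\!\int f\cdot J_\delta^2w\longrightarrow\int_0^t\!\!\int f\cdot w ,
\end{equation}
with a bound uniform in $t$ and $\delta$.

\medskip\noindent\textbf{Step 3: The local part.}
Define
\[
\mathcal N_t(z)=\frac12\|\Theta^{1/2}z(t)\|_2^2+\mu\int_0^t\|\Theta^{1/2}\nabla z\|_2^2\,ds .
\]
The heat equation for $J_\delta z$ gives $\mathcal N_t(J_\delta z)=\int_0^t\!\int f\cdot\Theta J_\delta^2z$. This is uniformly bounded, by \eqref{A1} and \eqref{A3}. Hence $z\in L^\infty_TL^2\cap L^2_TH^1$ and $\mathcal N_t(J_\delta z)\to\mathcal N_t(z)$. It follows that $w\in\mathcal V$, and so $\Theta z=u-w\in\mathcal V$. The limit in \eqref{A1} equals $\mathcal T_t(w)+\mathcal N_t(z)$.

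It remains to prove that $\mathcal N_t(z)=\mathcal T_t(\Theta z)$. We use a truncation of Brezis-Browder type \cite{BrBr}. For $L\ge1$ put
\[
\vartheta_L=(1+L^{-2}z\cdot\Theta z)^{-1/2},\qquad\beta_L(z)=L^2(\vartheta_L^{-1}-1),\qquad v_L=\nabla\beta_L(z)=\vartheta_L\Theta z .
\]
For fixed $L$, the gradient of $\beta_L$ is bounded. Its Hessian is bounded uniformly in $L$ and tends pointwise to $\Theta$. Apply the chain rule to $\beta_L(J_\delta z)$ and let $\delta\to0$. This gives
\[
\int\beta_L(z(t))\,dx+\mu\sum_l\int_0^t\!\!\int\nabla^2\beta_L(z)\,\partial_lz\cdot\partial_lz=\int_0^t\!\!\int f\cdot v_L=\mathcal T_t(v_L).
\]
As $L\to\infty$, the left-hand side tends to $\mathcal N_t(z)$, and $v_L\to\Theta z$ in $L^2_TH^1$. By \eqref{crw}, $\sum_i(\Theta z)_ib_i\in L^2_TL^2$. Dominated convergence therefore gives
\[
\sum_i(v_L)_ib_i=\vartheta_L\sum_i(\Theta z)_ib_i\longrightarrow\sum_i(\Theta z)_ib_i\quad\text{in }L^2_TL^2 .
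\]
Using \eqref{crw} once more, we conclude that $\mathcal T_t(v_L)\to\mathcal T_t(\Theta z)$. This completes the proof.\qed

\end{document}
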